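# The affine embedding conjecture for separated self-similar sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Huang and Rao conjectured that if a self-similar set $X$ embeds affinely in a totally disconnected self-similar set $Y$, then every contraction ratio of $X$ is a product of non-negative rational powers of the ratios of $Y$. We prove this in every dimension when $Y$ satisfies the open set condition or the weak separation condition, and also when $Y$ is uniformly disconnected. There is no assumption on the arithmetic of the ratios, on the rotations, on the dimensions, or on the overlaps of $X$. Under weak separation it is enough that $Y$ contains no line segment, and this condition is also necessary. We further show that such a set $Y$ has only countably many self-similar subsets up to similarity.

## 1. Introduction

An *IFS* is a finite family of contracting similarities of a Euclidean space. Throughout, $\Phi=(\varphi_i)_{i\in I}$ is an IFS with ratios $\alpha_i$ and attractor $X$, and $\Psi=(\psi_j)_{j\in J}$ is an IFS on $\mathbb R^d$ with ratios $\rho_j$ and attractor $Y$. Neither attractor is a single point. We say that $X$ *embeds affinely* in $Y$ if $g(X)\subset Y$ for an affine map $g$ that is injective on the affine hull of $X$.

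Which self-similar sets lie inside a given one? This question underlies the study of self-similar subsets of the Cantor set [FRW], of intersections of Cantor sets [FHR], and of self-similar unions of translates [Wa]. The basic conjecture is the following.

**Conjecture** (Feng–Huang–Rao [FHR, Conjecture 1.2]). *If $X$ and $Y$ are totally disconnected and $X$ embeds affinely in $Y$, then*
$$\text{for every } i\in I \text{ there are } t_{ij}\in\mathbb Q_{\ge0}\text{ with }\ \alpha_i=\prod_{j\in J}\rho_j^{\,t_{ij}}. \tag{$*$}$$

### Previous results

Write SSC and OSC for the strong separation condition and the open set condition.

* **Homogeneous targets.** If all $\rho_j$ are equal, $(*)$ holds under the SSC when $\dim_H Y<1/2$ [FHR]. On the line, the solutions of Furstenberg's intersection conjecture by Shmerkin [Sh] and Wu [Wu] settle the homogeneous separated case with $\dim_HY<1$.
* **Restrictions on dimension.** Feng and Xiong [FX] proved $(*)$ under the SSC when $\dim_HY$ is below an explicit threshold, which is at most $1/4$. Algom [Al1, Al2] treated sets of nearly equal dimension and several planar cases.
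* **Diophantine ratios on the line.** Algom, Hochman and Wu [AHW] considered strongly separated sets in $\mathbb R$, allowing $t_{ij}\in\mathbb Q$ of either sign. They proved this form of the conjecture for algebraic ratios and for almost every choice of ratios, and improved the Feng–Xiong threshold. Their method needs a property of multi-rotation orbits which can fail in general [Ho]. Shmerkin and Usuki [SU] recently proved the sharp intersection bound on the line under the OSC and a Diophantine condition on the logarithms of the ratios. This recovers and strengthens the Diophantine results of [AHW].

To our knowledge the conjecture has remained open even for strongly separated subsets of the line.

### New results

For a word $u=j_1\dots j_n$ put $\psi_u=\psi_{j_1}\circ\dots\circ\psi_{j_n}$ and $\rho_u=\rho_{j_1}\cdots\rho_{j_n}$. Define $\varphi_w$ and $\alpha_w$ likewise. The empty word is allowed. For $0<r\le1$ let $J(r)$ be the set of words $u$ such that $\rho_u\le r$ and no proper prefix of $u$ has this property. The *weak separation condition* (WSC) is
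$$\sup_{0<r\le 1,\ z\in\mathbb R^d}\#\{\psi_u:\ u\in J(r),\ \psi_u(Y)\cap B(z,r)\ne\emptyset\}<\infty .$$
Here maps are counted, not words. The SSC implies the OSC, and the OSC implies the WSC by the usual volume argument.

A set is *uniformly disconnected* if, for some $\varepsilon>0$, it contains no finite sequence $y_0,\dots,y_n$ with $y_0\neq y_n$ and $|y_i-y_{i-1}|\le\varepsilon|y_n-y_0|$ for all $i$.

We work under either of two hypotheses:

* **(a)** $\Psi$ satisfies the WSC, and $Y$ contains no line segment.
* **(b)** $Y$ is uniformly disconnected, with no assumption on $\Psi$.

**Theorem A.** *Assume (a) or (b). If $X$ embeds affinely in $Y$, then $(*)$ holds.*

This contains the whole conjecture as formulated in [AHW, Conjecture 1.1]. It also applies to connected targets such as the Koch curve. The next theorem constrains all the parameters of a self-similar subset, including its translations and rotations.

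**Theorem B.** *Assume (a) or (b). Let $K$ be the field of real numbers that are algebraic over the field generated by the coefficients of the maps $\psi_j$. Then every self-similar subset of $Y$ is similar to the attractor of an IFS with all coefficients in $K$. In particular, $Y$ has only countably many self-similar subsets up to similarity.*

A segment contains self-similar Cantor sets of every ratio in $(0,1/2)$. Hence, under the WSC, the following are equivalent:

1. $Y$ contains no segment.
2. Every self-similar set that embeds affinely in $Y$ satisfies $(*)$.
3. $Y$ has only countably many self-similar subsets up to similarity.

Both theorems also apply to self-similar subsets of a finite union of similar copies of $Y$, such as the unions of translates in [Wa]. Indeed, by Baire's theorem some cylinder of such a subset lies in a single copy.

**Corollary C.** *Let $X,Y\subset\mathbb R^d$, and suppose that $\Phi$ and $\Psi$ satisfy the OSC.*

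1. *If $Y$ contains no segment and $(*)$ fails, then $\dim_H(f(X)\cap Y)<\dim_HX$ for every $C^1$ diffeomorphism $f$ of $\mathbb R^d$.*
2. *Let $d=1$ and $\dim_HX,\dim_HY<1$. If $\alpha_w\ne\rho_u$ for all non-empty words $w,u$, then*
$$\sup_f\ \dim_H(f(X)\cap Y)<\min\{\dim_HX,\dim_HY\},$$
*where $f$ ranges over all $C^1$ diffeomorphisms of $\mathbb R$.*

Part 2 establishes the weak non-homogeneous intersection conjecture discussed in [AHW].

Two things are not proved here. We do not treat totally disconnected targets that satisfy neither (a) nor (b), which the original conjecture allows. We also do not obtain the sharp intersection bound of [SU] without its Diophantine hypothesis.

### Idea of the proof

Take $d=1$ and assume the SSC. An embedding $g$ produces further embeddings $\psi_u^{-1}g\varphi_w$. For $|w|=L$ there are exponentially many words but only polynomially many slopes. So either many of these embeddings coincide exactly, or many pairs differ by a small non-zero translation.

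Exact coincidences confine the slope of $g$ to a countable set. For a stationary random embedding, recurrence then yields a multiplicative relation between the ratios.

An inexact coincidence says that a piece of $g(X)$ can be moved by a tiny vector and still lie in $Y$. Such moves can be composed if they come from disjoint stretches of the coding. We have no lower bound on the lengths of the vectors. A counting argument nevertheless finds many that are nearly equal. Composing the corresponding moves gives a long approximate arithmetic progression in $Y$, which is impossible.

Renormalization of embeddings is used in [FHR, FX, AHW], and passing to a stationary process of magnifications goes back to Furstenberg [Fu]. In Section 4.3 each block length is chosen only after the depths reached by the previous one are known. The same scheme appears in the proof [OAI] of the exact overlaps conjecture (see also [KK] for that theorem). We use no result of those two papers, and no entropy or projection theorem.

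## 2. Preliminaries

We write $Df$ for the linear part of an affine map $f$, $\|\cdot\|$ for the operator norm, and $B_R$ for the closed ball of radius $R$ about $0$. Composition is written as juxtaposition.

Every infinite sequence over $J$ has exactly one prefix in $J(r)$, and $\rho_{\min}r<\rho_u\le r$ for $u\in J(r)$. By covering a large ball with smaller ones, the WSC gives for every $R>0$ a number $N(R)$ such that
$$\#\{\psi_u:\ u\in J(r),\ \psi_u(Y)\cap B(z,Rr)\ne\emptyset\}\le N(R)\qquad(0<r\le1,\ z\in\mathbb R^d). \tag{1}$$

The affine hull of $X$ is invariant under $\Phi$. We restrict $\Phi$ to it and identify it isometrically with $\mathbb R^\ell$, where $\ell\ge1$. Then
$$\|f\|_X=\max_{x\in X}|f(x)|$$
is a norm on the space of affine maps $\mathbb R^\ell\to\mathbb R^d$. Let $\Sigma=I^{\{0,1,2,\dots\}}$, let $\mu$ be the uniform Bernoulli measure on $\Sigma$, and let $\pi:\Sigma\to X$ be the coding map.

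### 2.1 Chains

A *$k$-chain* is a sequence $y_0,\dots,y_k$ for which there is a vector $b\ne0$ with
$$|y_i-y_{i-1}-b|\le |b|/k\qquad(1\le i\le k).$$
Similarities map $k$-chains to $k$-chains.

**Lemma 1.** *(i) Under (a), there is $k\ge2$ such that $Y$ contains no $k$-chain.*

*(ii) Under (b), the restriction of $\Psi$ to the affine hull of $Y$ satisfies (a).*

*Proof.* (i) Suppose that for every $k\ge 2$ there is a $k$-chain in $Y$, with vector $b_k$. Put $r_k=k|b_k|$. Since $|y_i-y_0-ib_k|\le|b_k|$, we have $r_k\le2\operatorname{diam}Y$, and the chain lies in $B(y_0,2r_k)$. By (1), the chain is covered by boundedly many sets $\psi_u(Y)$ that meet this ball, with $u\in J(r_k/(2\operatorname{diam}Y))$.

Apply the map $y\mapsto(y-y_0)/r_k$ and pass to a subsequence. The rescaled chains converge to a unit segment. The rescaled maps $\psi_u$ converge to non-degenerate similarities. So a segment is covered by finitely many similar copies of $Y$. By Baire's theorem one of them contains a segment, contrary to (a).

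(ii) This is a variant of an argument in [FHOR]. We may assume that $Y$ affinely spans $\mathbb R^d$. Uniform disconnectedness excludes segments, and it excludes $k$-chains for large $k$.

Suppose that the WSC fails. For the maps $\psi_u$ counted in its definition, the maps $(\psi_u-z)/r$ lie in a fixed compact set of similarities. By pigeonhole there are words $u,u'$ for which $f=\psi_u^{-1}\psi_{u'}-\mathrm{id}$ is non-zero and $\eta=\max_Y|f|$ is arbitrarily small.

We claim that for all $n\ge0$ and $\varepsilon>0$ there are $r>0$, vectors $b_1,\dots,b_n$, and points $y_A\in Y$ indexed by $A\subset\{1,\dots,n\}$, such that
$$\rho_{\min}r\le|b_i|\le r,\qquad \Big|y_A-y_\emptyset-\sum_{i\in A}b_i\Big|\le\varepsilon r .$$
The case $n=0$ is trivial. Given such data for $(n,\varepsilon/2)$, take $f$ as above with $\eta\le r$. Choose $z\in Y$ with $|f(z)|=\eta$, and a word $v$ with $z\in\psi_v(Y)$ and $\eta\le\rho_vr<\eta/\rho_{\min}$. Put
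$$y'_A=\psi_{uv}(y_A),\qquad y'_{A\cup\{n+1\}}=\psi_{u'v}(y_A)=y'_A+D\psi_u\,f(\psi_vy_A).$$
Also put $r'=\rho_{uv}r$, $b'_i=D\psi_{uv}b_i$ for $i\le n$, and $b'_{n+1}=D\psi_uf(z)$. The additional error is at most $\rho_{uv}\|Df\|\operatorname{diam}Y$. This is at most $\varepsilon r'/2$ when $\eta$ is small enough, which proves the claim.

Given $k$, take $\varepsilon=\rho_{\min}/(4k)$. Take $n$ so large that some $k$ of the vectors $b_i/r$ must be within $\rho_{\min}/(2k)$ of each other. Adding their indices to $A$ one at a time gives a $k$-chain in $Y$. For large $k$ this is a contradiction. ∎

**From now on we assume (a)**, as Lemma 1(ii) permits.

### 2.2 Blow-ups

**Lemma 2.** *Let $v^{(1)},v^{(2)},\dots$ be words over $J$, each a suffix of the next. The sets $\psi_{v^{(n)}}^{-1}(Y)$ increase with $n$, and for each $R$ their intersections with $B_R$ are eventually constant.*

*Proof.* The sets increase because $\psi_{v'}(Y)\subset Y$ for every word $v'$. Put
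$$\mathcal N(v)=\{\psi_v^{-1}\psi_u:\ u\in J(\rho_v),\ \psi_v^{-1}\psi_u(Y)\cap B_R\neq\emptyset\}.$$
Then $\psi_v^{-1}(Y)\cap B_R=\bigcup_{h\in\mathcal N(v)}h(Y)\cap B_R$, and $\#\mathcal N(v)\le N(R)$ by (1). If $u\in J(\rho_v)$, then $v'u\in J(\rho_{v'v})$. Hence $\mathcal N(v)\subset\mathcal N(v'v)$. An increasing sequence of sets of bounded cardinality is eventually constant. ∎

### 2.3 Non-concentration on quadrics

**Lemma 3.** *There are $C,\theta>0$, depending only on $\Phi$, with the following property. For every non-zero polynomial $Q$ on $\mathbb R^\ell$ of degree at most $2$ and every $L$, the proportion of words $w\in I^L$ for which $Q$ has a zero in $\varphi_w(X)$ is at most $C2^{-\theta L}$. Moreover,*
$$\lim_{\delta\to0}\ \sup_{f\ne0}\ \mu\{\omega:\ |f(\pi\omega)|<\delta\|f\|_X\}=0, \tag{2}$$
*where $f$ ranges over affine maps $\mathbb R^\ell\to\mathbb R^d$.*

*Proof.* We first show that no such $Q$ vanishes on all of $X$. If it did, $\nabla Q$ would be a non-zero affine map, so $\nabla Q(x)\ne0$ for some $x\in X$. For each $n$ write $x=\varphi_{w_n}(x_n)$ with $w_n\in I^n$ and $x_n\in X$, and let $O_n$ be the orthogonal part of $\varphi_{w_n}$. For $z\in X$,
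$$0=\alpha_{w_n}^{-1}Q(\varphi_{w_n}z)=\langle\nabla Q(x),O_n(z-x_n)\rangle+O(\alpha_{w_n}).$$
A subsequential limit is a non-constant affine function vanishing on $X$. This is impossible, since $X$ spans $\mathbb R^\ell$.

So each $Q$ has no zero on some cylinder $\varphi_v(X)$, and the same cylinder works for all nearby polynomials. By compactness of the unit sphere in the space of polynomials, $v$ can always be taken to have one fixed length $n$. Apply this to $Q\circ\varphi_w$: every word $w$ has an extension by $n$ letters on whose cylinder $Q$ has no zero. The proportion in question is therefore at most $(1-|I|^{-n})^{\lfloor L/n\rfloor}$.

If (2) failed, compactness would give an affine $f$ with $\|f\|_X=1$ and $\mu\{f\circ\pi=0\}>0$. This contradicts the first statement for $Q=|f|^2$. ∎

### 2.4 Branching

Fix an integer $\Lambda\ge2$ such that every bounded set of affine maps $\mathbb R^\ell\to\mathbb R^d$ can be partitioned into at most $\Lambda$ sets, each with at most a quarter of its diameter in $\|\cdot\|_X$.

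Let $F$ be a finite set of such maps. Call $h\in F$ *$n$-branching in $F$* if there are $h_1,\dots,h_n\in F\setminus\{h\}$ with
$$\|h_{i+1}-h\|_X\le\tfrac12\|h_i-h\|_X\qquad(1\le i<n).$$

**Lemma 4.** *At most $\Lambda^{n-1}$ elements of $F$ are not $n$-branching in $F$.*

*Proof.* It suffices to show that every finite set $F'$ with more than $\Lambda^{n-1}$ elements has an element that is $n$-branching in $F'$. We then apply this to the set of exceptional elements of $F$.

The case $n=1$ is clear. For $n>1$, let $\Delta=\operatorname{diam}F'$ and partition $F'$ as above. Some part has more than $\Lambda^{n-2}$ elements. By induction it contains an element $h$ that is $(n-1)$-branching in that part, with all distances at most $\Delta/4$. Some element of $F'$ is at distance at least $\Delta/2$ from $h$. Put it first in the list. ∎

The bound does not depend on the smallest distance in $F$. This is why no Diophantine hypothesis will be needed.

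## 3. A stationary process of embeddings

Let $g:\mathbb R^\ell\to\mathbb R^d$ be an injective affine map with $g(X)\subset Y$. Let $\mathcal K$ be the set of affine maps $h$ such that $h(X)\cap Y\ne\emptyset$ and
$$Dh=\lambda\,O\,(Dg)\,O'\quad\text{for some }\lambda\in[1,\rho_{\min}^{-1}],\ O\in O(d),\ O'\in O(\ell).$$
This is a compact set of injective maps. Put $\rho_*=\rho_{\min}\alpha_{\min}$. Let $V$ be the finite set of words $v$ over $J$ with $\rho_v\ge\rho_*$, including the empty word.

For a sequence $(g_t,\omega_t,v_t)_{t\in\mathbb Z}$ in $\mathcal K\times I\times V$ and $s\le t$, write
$$\omega_{s,t}=\omega_s\cdots\omega_{t-1},\qquad v_{s,t}=v_s\cdots v_{t-1},\qquad \omega_t^+=(\omega_n)_{n\ge t}\in\Sigma,\qquad x_t=\pi(\omega_t^+).$$
The *past at time $t$* is
$$\xi_t=\big((g_{t+n})_{n\le0},\ (\omega_{t+n},v_{t+n})_{n<0}\big).$$
It takes values in a compact metric space $\Xi$.

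**Proposition 5.** *There are $N<\infty$ and a stationary process $(g_t,\omega_t,v_t)_{t\in\mathbb Z}$ such that almost surely, for all $t$,*
$$g_{t+1}=\psi_{v_t}^{-1}g_t\varphi_{\omega_t},\qquad g_t(x_t)\in Y, \tag{3}$$
*and such that for every $t$ and every Borel set $E\subset\Xi\times\Sigma$,*
$$\mathbb P\big((\xi_t,\omega_t^+)\in E\big)\le N\,\sup_{\xi\in\Xi}\ \mu\{\omega:(\xi,\omega)\in E\}. \tag{4}$$

*Proof.* Order $J$. Choose $\omega\in\Sigma$ with law $\mu$, and take the lexicographically least $\Psi$-coding of $g(\pi\omega)$. This coding is a Borel function of $\omega$. For $t\ge0$ let $U_t$ be its prefix in $J(\alpha_{\omega_{0,t}})$. Define
$$g_t=\psi_{U_t}^{-1}g\varphi_{\omega_{0,t}},\qquad U_{t+1}=U_tv_t .$$
Then $g_t\in\mathcal K$, $v_t\in V$, and (3) holds for $t\ge0$. Fill in the negative times with a fixed element of $\mathcal K\times I\times V$.

Given $w=\omega_{0,t}$, the set $\psi_{U_t}(Y)$ meets $g\varphi_w(X)$. By (1), the map $\psi_{U_t}$ has at most $N=N(\|Dg\|\operatorname{diam}X)$ possible values. The same bound holds for the word $U_t$. Indeed, if two distinct words in $J(\alpha_w)$ define the same map, the lexicographically larger one is never a prefix of a least coding.

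The past $\xi_t$ is a function $\xi(w,U_t)$ of $w$ and $U_t$. Hence the law of $(\xi_t,\omega_t^+)$ is at most $\kappa_t\otimes\mu$, where
$$\kappa_t=|I|^{-t}\sum_{w\in I^t}\ \sum_{U\text{ possible given }w}\delta_{\xi(w,U)}$$
has total mass at most $N$.

Let $P_t$ be the law of the whole sequence shifted by $t$. Choose a subsequence of $T\to\infty$ along which $T^{-1}\sum_{t<T}P_t\to\mathbb P$ and $T^{-1}\sum_{t<T}\kappa_t\to\kappa$ weakly. The measure $\mathbb P$ is shift-invariant. The conditions (3) are closed, so they hold $\mathbb P$-almost surely. Inequalities between measures pass to weak limits, so under $\mathbb P$ the law of $(\xi_0,\omega_0^+)$ is at most $\kappa\otimes\mu$. Since $\kappa$ has mass at most $N$, this gives (4). ∎

From now on $(g_t,\omega_t,v_t)$ denotes this stationary process. Define
$$Z_t=\bigcup_{s\le t}\psi_{v_{s,t}}^{-1}(Y).$$
The set $Z_t$ is determined by $\xi_t$, and
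$$Z_t=\psi_{v_{s,t}}^{-1}(Z_s)\qquad(s\le t).$$
By Lemma 2, $Z_t$ is closed, and for fixed $R$ the random set $Z_t\cap B_R$ takes only countably many values. Every finite subset of $Z_t$ lies in a similar copy of $Y$.

**Lemma 6.** *Almost surely $g_0(X)\subset Z_0$.*

*Proof.* For $h\in\mathcal K$ let $E(h)=\{\omega\in\Sigma:h(\pi\omega)\in Y\}$. By martingale convergence, at $\mu$-almost every point of $E(h)$ the relative measure of $E(h)$ in the length-$t$ cylinder about that point tends to $1$. By (3) we have $\omega_0^+\in E(g_0)$. So (4) gives
$$\mu\big(E(g_0)\mid[\omega_{0,t}]\big)\to1\quad\text{almost surely.}$$

Put $q_t=\mu\{\omega':g_t(\pi\omega')\in Z_t\}$. If $\omega_{0,t}\omega'\in E(g_0)$, then $g_t(\pi\omega')\in\psi_{v_{0,t}}^{-1}(Y)\subset Z_t$. Hence $q_t\to1$ almost surely. The sequence $(q_t)$ is stationary, so $q_0=1$ almost surely. The lemma follows because $Z_0$ is closed and $\mu$ has full support. ∎

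## 4. The resonance theorem

Let $h:\mathbb R^\ell\to\mathbb R^d$ be affine. Say that $h$ *synchronizes* a set $W\subset I^L$ if there are words $u(w)$ over $J$, for $w\in W$, such that
$$\rho_{u(w)}\quad\text{and}\quad\psi_{u(w)}^{-1}h\varphi_w\quad\text{do not depend on }w\in W. \tag{5}$$
Let $\sigma_L(h)$ be the maximum of $\#W/|I|^L$ over such sets. It is a Borel function of $h$. Call $h$ *resonant* if
$$\limsup_{L\to\infty}\frac1L\log\sigma_L(h)=0 .$$

**Theorem 7.** *Almost surely $g_0$ is resonant.*

The rest of this section proves Theorem 7. Suppose it is false. Then there are $\varepsilon>0$ and $L_0$ such that the set
$$\mathcal G=\{h\in\mathcal K:\ \sigma_L(h)\le2^{-\varepsilon L}\text{ for all }L\ge L_0\}$$
satisfies $p:=\mathbb P(g_0\in\mathcal G)>0$. Fix constants as follows.

* Let $k$ be as in Lemma 1(i), and put $\gamma=1/(3k^2)$.
* Choose $R>1$ with $h(X)\subset B_{R-1}$ for all $h\in\mathcal K$.
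* Choose $\delta\in(0,1)$ such that the supremum in (2) is at most $p/(4N)$.
* Choose an integer $G\ge1$ such that every affine $f$ satisfies
$$\|Df\|\,\alpha_{\max}^G\operatorname{diam}X\le\gamma\delta\|f\|_X. \tag{6}$$
* Put $c=\varepsilon/(2\log_2\Lambda)$.

### 4.1 Detours

A *window* is an interval $[s,t]$ with integers $0\le s<t$. We regard elements of $V^{t-s}$ as words over $J$ by concatenation. A *detour* for the window $[s,t]$ is a pair $(w,u)\in I^{t-s}\times V^{t-s}$ satisfying the following conditions.

* **(D1)** $\rho_u=\rho_{v_{s,t}}$ and $\|D(\psi_{v_{s,t}}\psi_u^{-1})-\mathrm{Id}\|\le\gamma$.
* **(D2)** $\psi_u^{-1}(Z_s)\cap B_R=Z_t\cap B_R$.
* **(D3)** The *defect* $f=\psi_u^{-1}g_s\varphi_w-g_t$ satisfies $0<\|f\|_X\le1/(2k)$.

The detours for $[s,t]$ and their defects are determined by $\xi_t$. A detour is *visible* if $|f(x_t)|\ge\delta\|f\|_X$.

Write $\Phi_t=\varphi_{\omega_{0,t}}$, $\Psi_t=\psi_{v_{0,t}}$ and $\lambda_t=\rho_{v_{0,t}}$. Thus
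$$g_t=\Psi_t^{-1}g_0\Phi_t,\qquad Z_t=\Psi_t^{-1}(Z_0),\qquad \rho_*\lambda_t\le\lambda_{t+1}\le\lambda_t .$$
The *size* and the *displacement* of a detour are
$$r=\lambda_t\|f\|_X,\qquad b=D\Psi_t\,f(x_t).$$
A visible detour satisfies $\delta r\le|b|\le r$.

**Lemma 8.** *Almost surely there do not exist visible detours for $k$ windows $[s_1,t_1],\dots,[s_k,t_k]$, with $t_i+G\le s_{i+1}$ for $i<k$, whose sizes and displacements satisfy*
$$r_i\le2r_j,\qquad|b_i-b_1|\le\gamma|b_1|\qquad(1\le i,j\le k).$$

*Proof.* Fix a sample point at which (3) and Lemma 6 hold. Suppose that $(w_i,u_i)$ are such detours, with defects $f_i$. We construct a $k$-chain in $Z_0$.

Put $X_t=\Phi_t(X)$. These sets decrease, and all contain $x_0$. Define
$$S_i=\Phi_{s_i}\varphi_{w_i}\Phi_{t_i}^{-1},\qquad T_i=\Psi_{t_i}\psi_{u_i}^{-1}\Psi_{s_i}^{-1}.$$
Then $S_i(X_{t_i})\subset X_{s_i}$. By (D1), $T_i$ is an isometry with $\|DT_i-\mathrm{Id}\|\le\gamma$. By (D2),
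$$T_i(Z_0)\cap\Psi_{t_i}(B_R)\subset Z_0. \tag{7}$$
By the definition of the defect,
$$T_ig_0S_i=\Psi_{t_i}(g_{t_i}+f_i)\Phi_{t_i}^{-1}=g_0+e_i,\qquad e_i:=(D\Psi_{t_i})\,f_i\,\Phi_{t_i}^{-1}. \tag{8}$$
Note that $|e_i|\le r_i$ on $X_{t_i}$, and that $e_i(x_0)=b_i$.

*Step 1: the detours can be composed.* Put $t_0=0$. For $1\le i\le k+1$ and $i-1\le j\le k$ let
$$F_{i,j}=T_j\cdots T_i\,g_0\,S_i\cdots S_j,$$
with $F_{i,i-1}=g_0$. We claim that for $z\in X_{t_j}$,
$$F_{i,j}(z)\in Z_0,\qquad|F_{i,j}(z)-g_0(z)|\le r_i+\dots+r_j. \tag{9}$$

We use induction on $j$. For $j=i-1$ this is Lemma 6. For $j\ge i$ we have $F_{i,j}(z)=T_jF_{i,j-1}(S_jz)$, and $S_jz\in X_{s_j}\subset X_{t_{j-1}}$. The induction hypothesis gives
$$F_{i,j}(z)\in T_j(Z_0),\qquad |F_{i,j}(z)-T_jg_0S_j(z)|\le r_i+\dots+r_{j-1}.$$
Together with (8), this proves the inequality in (9).

By (D3), the right side of that inequality is at most $2kr_j\le\lambda_{t_j}$. Also $g_0(z)\in\Psi_{t_j}g_{t_j}(X)\subset\Psi_{t_j}(B_{R-1})$. Therefore $F_{i,j}(z)\in\Psi_{t_j}(B_R)$, and (7) gives $F_{i,j}(z)\in Z_0$.

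*Step 2: the resulting points form a chain.* Put $y_i=F_{i,k}(x_0)\in Z_0$ for $1\le i\le k+1$. For $i\le k$ let
$$z_i=S_{i+1}\cdots S_k(x_0),\qquad O_i=D(T_k\cdots T_{i+1}),$$
where empty products are the identity. By (8),
$$y_i-y_{i+1}=O_i\,e_i(z_i).$$
The matrix $O_i$ is orthogonal, and $\|O_i-\mathrm{Id}\|\le(k-1)\gamma$.

Both $z_i$ and $x_0$ lie in $X_{t_i+G}$. So their preimages under $\Phi_{t_i}$ are within $\alpha_{\max}^G\operatorname{diam}X$ of each other. By (6) and visibility,
$$|e_i(z_i)-b_i|\le\gamma\delta r_i\le\gamma|b_i|.$$
Since $|b_i|\le 2|b_1|$, it follows that
$$|y_i-y_{i+1}-b_1|\le k\gamma|b_i|+\gamma|b_1|\le3k\gamma|b_1|=|b_1|/k .$$
As $b_1\ne0$, the points $y_{k+1},\dots,y_1$ form a $k$-chain in $Z_0$. They lie in a similar copy of $Y$, contrary to the choice of $k$. ∎

### 4.2 There are many detours

**Lemma 9.** *For every $\eta\in(0,1/(2k)]$ there are an integer $L\ge G$, a number $\eta'\in(0,\eta)$, and a measurable random set $\mathcal D$ of visible detours for $[0,L]$ with the following properties. The norms of their defects lie in $[\eta',\eta]$, any two of these norms differ by a factor of at least $2$, and*
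$$\mathbb E\,\#\mathcal D\ge pcL/4 .$$

*Proof.* Since $Z_0\cap B_R$ takes countably many values, there is a finite family $\mathcal P$ of sets with
$$\mathbb P(Z_0\cap B_R\in\mathcal P)\ge1-p/8 .$$
By stationarity the same holds with $Z_L$ in place of $Z_0$, for every $L$. Partition $O(d)$ into finitely many Borel cells of diameter at most $\gamma$. Partition $\mathcal K$ into finitely many Borel cells of $\|\cdot\|_X$-diameter at most $\eta$. Let $L\ge\max(L_0,G)$ be large, and put $n=\lceil cL\rceil$.

Fix a past $\xi_0$ with $g_0\in\mathcal G$. Call $(w,u)\in I^L\times V^L$ *admissible* if
$$h_{w,u}:=\psi_u^{-1}g_0\varphi_w\in\mathcal K\qquad\text{and}\qquad\psi_u^{-1}(Z_0)\cap B_R\in\mathcal P .$$
The *type* of an admissible pair consists of four items:

* the number $\rho_u$;
* the cell containing $\rho_u^{-1}D\psi_u$;
* the cell containing $h_{w,u}$;
* the set $\psi_u^{-1}(Z_0)\cap B_R$.

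The number $\rho_u$ depends only on how often each element of $V$ occurs in $u$. So there are at most $C_\eta(L+1)^{|V|}$ types, where $C_\eta$ does not depend on $L$ or $\xi_0$.

For a type $\tau$, let $F_\tau$ be the set of maps $h_{w,u}$ coming from admissible pairs of type $\tau$. Call such a pair *poor* if $h_{w,u}$ is not $n$-branching in $F_\tau$.

For fixed $\tau$ and $h\in F_\tau$, consider the words $w$ that occur in a pair of type $\tau$ with $h_{w,u}=h$. They form a set synchronized by $g_0$, so their proportion in $I^L$ is at most $2^{-\varepsilon L}$. By Lemma 4, the proportion of words $w$ that occur in some poor pair is at most
$$C_\eta(L+1)^{|V|}\Lambda^{n-1}2^{-\varepsilon L}\le C_\eta(L+1)^{|V|}2^{-\varepsilon L/2}.$$
Fix $L$ so that this is at most $p/(8N)$. By (4), the probability that $g_0\in\mathcal G$ and $\omega_{0,L}$ occurs in a poor pair is at most $p/8$.

The actual pair $(w,u)=(\omega_{0,L},v_{0,L})$ has $h_{w,u}=g_L\in\mathcal K$ and $\psi_u^{-1}(Z_0)=Z_L$. Hence, with probability at least $p-p/8-p/8=3p/4$, we have $g_0\in\mathcal G$ and the actual pair is admissible and not poor. In that case $g_L$ is $n$-branching among the maps of its type.

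Any admissible pair of this type whose map differs from $g_L$ is a detour, with defect of norm at most $\eta$. So, with probability at least $3p/4$, the window $[0,L]$ has $n$ detours with defects satisfying
$$\|f_1\|_X\le\eta,\qquad0<\|f_{i+1}\|_X\le\tfrac12\|f_i\|_X\quad(1\le i<n).$$

Let $A$ be the event that such detours exist with, in addition, $\|f_n\|_X\ge\eta'$. Choose $\eta'\in(0,\eta)$ so small that $\mathbb P(A)\ge p/2$. On $A$, select the first such $n$-tuple in a fixed ordering of $(I^L\times V^L)^n$.

The event $A$ and the selected defects are functions of $\xi_L$. By (4) at time $L$ and the choice of $\delta$, for each $i\le n$,
$$\mathbb P\big(A\text{ holds and }|f_i(x_L)|<\delta\|f_i\|_X\big)\le p/4 .$$
Let $\mathcal D$ consist of the visible selected detours on $A$, and let it be empty off $A$. Then $\mathbb E\,\#\mathcal D\ge np/4\ge pcL/4$. ∎

### 4.3 Many detours have nearly the same displacement

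Partition the annulus $\{b\in\mathbb R^d:\delta/2\le|b|\le1\}$ into finitely many Borel cells of diameter at most $\gamma\delta/2$. Let $\Lambda'$ be their number. Put
$$C_1=2\Lambda'\log_2(1/\rho_*),$$
and fix an integer $m\ge8kC_1/(pc)$.

We apply Lemma 9 at $m$ successive *levels*. Start with $\eta_1=1/(2k)$. Given $\eta_q$, let $L_q$, $\eta_q'$ and $\mathcal D_q$ be provided by Lemma 9, and put
$$\eta_{q+1}=\tfrac12\,\eta'_q\,\rho_*^{\,L_q+G}. \tag{10}$$
The numbers $\eta_q$ and $\eta'_q$ decrease with $q$.

Let $T$ be a large common multiple of $2L_1,\dots,2L_m$. At level $q$ use the windows
$$[2jL_q,(2j+1)L_q],\qquad0\le j<T/(2L_q).$$
In each of them, select the detours given by $\mathcal D_q$ for the process shifted by $2jL_q$. By stationarity, the expected number of selected detours, summed over all levels and windows, is at least
$$\sum_{q=1}^m\frac{T}{2L_q}\cdot\frac{pcL_q}{4}=\frac{mpcT}{8}\ge kC_1T. \tag{11}$$

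Give each selected detour a *label* with two entries. The first is the integer $M$ with $2^{-M-1}<r\le2^{-M}$. The second is the cell of the annulus containing $2^Mb$. This vector lies in the annulus because the detour is visible.

All sizes satisfy $\rho_*^T\eta'_m\le r\le1$. So for large $T$ there are at most $C_1T$ possible labels. By (11), with positive probability some $k$ selected detours share a label. Their sizes differ by factors less than $2$, and their displacements satisfy
$$|b_i-b_j|\le2^{-M}\gamma\delta/2\le\gamma|b_j| .$$

It remains to show that any two of their windows are separated by a gap of at least $G$.

Suppose first that two of the detours have the same level. They cannot belong to the same window, since their sizes would then differ by a factor of at least $2$. Distinct windows of level $q$ are separated by at least $L_q\ge G$.

Now suppose that they have levels $q<\tilde q$, sizes $r,\tilde r$, and windows ending at times $t,\tilde t$. By (10),
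$$\lambda_t\eta_q'\le r<2\tilde r\le2\lambda_{\tilde t}\,\eta_{q+1}=\lambda_{\tilde t}\,\rho_*^{L_q+G}\eta'_q\le\lambda_{\tilde t+L_q+G}\,\eta_q' .$$
Since $(\lambda_t)$ is non-increasing, $t>\tilde t+L_q+G$. So the window of level $q$ begins more than $G$ steps after the other one ends.

Listed in time order, these $k$ detours contradict Lemma 8. This proves Theorem 7. ∎

## 5. Proofs of the main results

Both theorems use the following observation. Let $\Phi'=(\varphi'_i)_{i\in I}$ be another IFS on $\mathbb R^\ell$, possibly equal to $\Phi$. Suppose that (5) holds for $(h,\Phi)$ and for $(h',\Phi')$, with the same set $W$ and the same words $u(w)$. Then $h\varphi_w=\psi_{u(w)}h_*$ and $h'\varphi'_w=\psi_{u(w)}h'_*$ for fixed maps $h_*,h'_*$. Hence, for fixed points $x,x'$,
$$|h(\varphi_wx)-h'(\varphi'_wx')|=\rho_{u(w)}\,|h_*(x)-h'_*(x')|\quad\text{does not depend on }w\in W. \tag{12}$$

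### Proof of Theorem A

*Step 1: resonant maps have only countably many linear parts.* Let $C,\theta$ be as in Lemma 3. A resonant map $h$ satisfies (5) for some data $(L,W,u(\cdot))$ with
$$\#W/|I|^L>C2^{-\theta L}.$$
There are only countably many such data, so it suffices to show that they determine $Dh$.

Suppose that $h'$ satisfies (5) with the same data. Take $\Phi'=\Phi$ and $x'=x\in X$ in (12). Then for some constant $a$, the polynomial
$$Q(z)=|h(z)-h'(z)|^2-a$$
has a zero in $\varphi_w(X)$ for every $w\in W$. By Lemma 3, $Q$ is identically zero. Hence $Dh=Dh'$.

*Step 2: one multiplicative relation.* By Theorem 7 and Step 1, there is a matrix $A$ with $\mathbb P(Dg_0=A)>0$. By Poincaré recurrence there is $t\ge1$ such that $Dg_0=Dg_t=A$ with positive probability. On the other hand, (3) gives
$$\|Dg_t\|=\frac{\alpha_{\omega_{0,t}}}{\rho_{v_{0,t}}}\,\|Dg_0\| .$$
We conclude that
$$\alpha_w=\rho_u\quad\text{for some non-empty word }w\text{ over }I\text{ and some word }u\text{ over }J. \tag{13}$$
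This holds for every IFS whose attractor is not a point and embeds affinely in $Y$.

*Step 3: each ratio separately.* Fix $i\in I$. Since $X$ is not a point, there is $i'\in I$ such that $\varphi_i$ and $\varphi_{i'}$ have different fixed points. For $n\ge1$ consider the IFS
$$\{\varphi_i^n\varphi_{i'},\ \varphi_{i'}\varphi_i^n\}.$$
Its two maps have different fixed points. To see this, note that if $z$ is the fixed point of the first map, then $\varphi_{i'}(z)$ is the fixed point of the second. If these were equal, $z$ would be fixed by $\varphi_{i'}$ and by $\varphi_i^n$, hence by $\varphi_i$.

So the attractor of this IFS is not a point, and it lies in $X$. Both maps have ratio $\alpha_i^n\alpha_{i'}$. By (13),
$$\log\alpha_i+\tfrac1n\log\alpha_{i'}\in\mathcal C:=\sum_{j\in J}\mathbb Q_{\ge0}\log\rho_j\qquad\text{for all }n\ge1 .$$

Regard $\mathcal C$ as a cone in the finite-dimensional $\mathbb Q$-vector space spanned by the logarithms of all the ratios of $\Phi$ and $\Psi$. It is finitely generated. By Farkas' lemma over $\mathbb Q$, it is an intersection of half-spaces $\{\chi\ge0\}$, where each $\chi$ is a $\mathbb Q$-linear functional. For each such $\chi$,
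$$\chi(\log\alpha_i)+\tfrac1n\chi(\log\alpha_{i'})\ge0\qquad\text{for all }n\ge1 .$$
Letting $n\to\infty$ gives $\chi(\log\alpha_i)\ge0$. Hence $\log\alpha_i\in\mathcal C$, which is $(*)$. ∎

### Proof of Theorem B

Let $X\subset Y$ be self-similar. After identifying its affine hull with $\mathbb R^\ell$, we have an isometric embedding $g$. Every element of $\mathcal K$ is then a similarity from $\mathbb R^\ell$ into $\mathbb R^d$. By Theorem 7 there is a resonant similarity $h$. In case (b) we apply Theorem 7 inside the affine hull of $Y$ and then regard $h$ as a map into $\mathbb R^d$, which does not affect (5). By Theorem A, every $\alpha_i$ lies in $K$.

Consider the ideal of all polynomials over $K$ that vanish at the tuple of coefficients of $(\Phi,h)$. It is finitely generated. The field $K$ is real closed. By the Tarski–Seidenberg principle, a finite system of polynomial equations and inequalities over $K$ that has a real solution also has a solution in $K$. So the ideal has a zero $(\Phi',h')$ with coefficients in $K$ and with $Dh'\ne0$.

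The pair $(\Phi',h')$ satisfies every polynomial equation over $K$ that $(\Phi,h)$ satisfies. This has three consequences.

* We have $(D\varphi_i')^{\mathsf T}D\varphi'_i=\alpha_i^2\,\mathrm{Id}$. So $\Phi'$ is an IFS with the same ratios as $\Phi$. Call its attractor $X'$.
* The matrix $(Dh')^{\mathsf T}Dh'$ is a non-zero scalar matrix. So $h'$ is a similarity.
* Whenever (5) holds for $(h,\Phi)$, it holds for $(h',\Phi')$ with the same data.

The maps $\hat\varphi_i=\varphi_i\times\varphi_i'$ form an IFS of similarities on $\mathbb R^{2\ell}$. Its attractor $\hat X$ projects onto $X$ and onto $X'$. Let $E$ be the affine hull of $\hat X$, and let $\hat C,\hat\theta$ be the constants of Lemma 3 for this IFS on $E$. Put
$$F(x,x')=h(x)-h'(x').$$

Since $h$ is resonant, it synchronizes some $W\subset I^L$ with $\#W/|I|^L>\hat C2^{-\hat\theta L}$. Fix $\hat x\in\hat X$. By (12), $|F(\hat\varphi_w\hat x)|$ does not depend on $w\in W$. By Lemma 3, $|F|^2$ is constant on $E$. Hence the affine map $F$ is constant on $E$.

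Thus $h(X)$ is a translate of $h'(X')$, so $X$ is similar to $X'$. The last assertion of the theorem follows because $K$ is countable. ∎

### Proof of Corollary C

We use the following case of [FHR, Theorem 1.1]. Suppose that $\Phi$ and $\Psi$ satisfy the OSC on $\mathbb R^d$ and that $X$ does not embed affinely in $Y$. Then $\dim_H(Y\cap f(X))<\dim_HX$ for every $C^1$ diffeomorphism $f$. Moreover, the inequality remains strict after taking the supremum over all $f$ for which the condition number of $D(f^{-1})$ on $Y$ is bounded by a given constant.

Part 1 follows from this and Theorem A.

In part 2, neither set contains a segment. If one embedded affinely in the other, Theorem A would give $\alpha_w=\rho_u$ for some non-empty words $w,u$. So neither embeds in the other. On the line every condition number equals $1$. Applying the cited theorem in both directions gives the claim. ∎
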